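# Hodge–de Rham degeneration for arbitrary Lagrangian intersections

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $L,M$ be holomorphic Lagrangian submanifolds with compact intersection. Under a Kähler or projectivity hypothesis, we prove that $\operatorname{Ext}^*(K_L^{1/2},K_M^{1/2})$ has the same dimension, degree by degree, as the vanishing-cycle cohomology of $L\cap M$. The intersection may be singular and non-reduced. It follows that the quantized Ext groups are free over $\mathbb C[[\hbar]]$. We also prove a Kodaira–Nakano vanishing theorem. Finally, we show that the Behrend–Fantechi conjecture, which uses the virtual de Rham complex in place of vanishing cycles, fails for singular intersections.

## 1. Introduction

Let $X$ be a holomorphic symplectic manifold of dimension $2n$. Let $L,M$ be closed Lagrangian submanifolds with chosen square roots
$$\mathcal L=K_L^{1/2},\qquad \mathcal N=K_M^{1/2}.$$
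Throughout, the analytic space $Z=L\cap M$ is compact. It is locally a critical locus, and the local sheaves of vanishing cycles glue to a perverse sheaf $P$ on $Z$ [BBDJS, Bu].

### The problem and previous results

Behrend and Fantechi proposed a Hodge theorem for Lagrangian intersections [BF, Conjecture 5.8]. In the form with square roots given in [Ml1], it predicts that under Kähler-type hypotheses
$$\dim\operatorname{Ext}^k_X(\mathcal L,\mathcal N)=\dim\mathbb H^k\big(Z,(\mathcal E^\bullet,d)\big). \tag{BF}$$
Here $\mathcal E^q=\mathcal Ext^q_X(\mathcal L,\mathcal N)$ and $d$ is their virtual de Rham differential. One can ask the same question with $P[-n]$ in place of $(\mathcal E^\bullet,d)$; compare [GB, §9]. The two questions agree when the intersection is clean, that is, when $Z$ is smooth.

The best previous results that I know are the following.

* **Clean intersections.** Mladenov proved the equality when $Z$ is smooth and Kähler [Ml1]. His 2026 extension to categories of Lagrangians also assumes clean intersections [Ml2].
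* **A global potential.** When $X=T^*L$ and $M$ is the graph of $df$, the equality with $P$ is the Barannikov–Kontsevich theorem. See Sabbah [Sab], Ogus–Vologodsky [OV], and Mochizuki [Mo2] for the Kähler case.
* **An inequality in general.** The comparison theorem of Gunningham and Safronov [GS] implies $\dim\operatorname{Ext}^k_X(\mathcal L,\mathcal N)\ge\dim\mathbb H^{k-n}(Z,P)$.

### New results

We need neither cleanness nor a global potential. Let $\mathcal A$ be the canonical deformation quantization of $X$ over $\mathbb C[[\hbar]]$, and let $\mathcal L_\hbar,\mathcal N_\hbar$ be the canonical quantizations of $\mathcal L,\mathcal N$.

**Theorem A.** *Suppose that $Z_{\rm red}$ is projective, or that $Z$ has a Kähler neighbourhood in $L$. Let $E$ be a unitary local system on a neighbourhood of $Z$ in $X$. Then for every $k$:*

1. $\dim\operatorname{Ext}^k_X(\mathcal L,\mathcal N\otimes E)=\dim\mathbb H^{k-n}(Z,P\otimes E)$.
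2. *The $\mathbb C[[\hbar]]$-module $\operatorname{Ext}^k_{\mathcal A}(\mathcal L_\hbar,\mathcal N_\hbar\otimes E)$ is free, and its reduction modulo $\hbar$ is $\operatorname{Ext}^k_X(\mathcal L,\mathcal N\otimes E)$.*

The proof also gives a Hodge filtration on the Ext groups; see (10). Compactness alone is not enough. For the Iwasawa manifold $L=M\subset T^*L$, the two sides of (1) in degree one are $5$ and $4$.

**Theorem B.** *Let $A$ be a line bundle on $M$ that is ample on $Z_{\rm red}$. Then*
$$\operatorname{Ext}^k_X(\mathcal L,\mathcal N\otimes A)=0\quad(k>n),\qquad \operatorname{Ext}^k_X(\mathcal L,\mathcal N\otimes A^{-1})=0\quad(k<n).$$

**Theorem C.** *There is an example with $X$ quasi-projective, $n=3$, $Z$ projective and $\mathcal L,\mathcal N$ trivial, in which*
$$\operatorname{Ext}^4_X(\mathcal L,\mathcal N)=0,\qquad \dim\mathbb H^4(Z,(\mathcal E^\bullet,d))\ge2.$$

Thus (BF) is false as written, and becomes true when the virtual de Rham complex is replaced by $P[-n]$.

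### The method

One step resembles a construction of Park, Terilla and Tradler [PTT, §4], whose language we borrow. They deform a module over a quantized algebra by evolving its vacuum, $\varphi\rightsquigarrow e^{-\Pi/\hbar}\varphi$. Differentiating the evolving vacuum gives a flat connection on the resulting family. For unobstructed backgrounds they show that the quantum cohomology module is the classical one tensored with $\mathbb C[[\hbar]]$.

Here a local polarization of $X$ presents $M$ as the graph of $df$, with vacuum $e^{f/\hbar}$. Changing the polarization evolves the vacuum. Differentiating it gives a connection with two different graded limits: transport of half-densities on $M$, and flat transport of vanishing cycles. This lets us glue the local Hodge theory into a filtration of the coherent sheaf $\mathcal N$, from which the missing upper bound for Ext follows.

## 2. Results used

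We may replace $X$ by any neighbourhood of $Z$.

### 2.1. The perverse sheaf and quantization

Let $f$ be a holomorphic function on a manifold $U$ that vanishes on its critical set. Write $P_f$ for its perverse sheaf of vanishing cycles, with $P_0=\mathbb C[\dim U]$.

**(P)** [BBDJS, Theorem 6.9; Bu]. Identify $X$ locally with $T^*L$, so that $M$ is the graph of such a $df$. Then there is a local isomorphism $P\cong P_f$, canonical up to sign. Suppose $f_0,f_1$ arise in this way and $f_1\circ\theta=f_0$, where $\theta$ is a local biholomorphism of $L$ that is the identity on the analytic subspace $Z$. Then the transition $P_{f_0}\cong P_{f_1}$ is, up to sign, the isomorphism induced by $\theta$.

**(Q)** The algebroid $\mathcal A$ of [PS] has coherent $\hbar$-torsion-free modules $\mathcal L_\hbar,\mathcal N_\hbar$ with reductions $\mathcal L,\mathcal N$ [DS; see also Ml1]. For a local system $E$, put
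$$C=R\operatorname{Hom}_{\mathcal A}(\mathcal L_\hbar,\mathcal N_\hbar\otimes E).$$
Since $Z$ is compact, $C$ has finitely generated cohomology over $\mathbb C[[\hbar]]$. Its derived reduction modulo $\hbar$ is $R\operatorname{Hom}_X(\mathcal L,\mathcal N\otimes E)$ [KS, Chapters 1–3]. By [GS, Theorem A], as restated in [Ml2, Theorem 3.13.1],
$$R\mathcal Hom_{\mathcal A}(\mathcal L_\hbar,\mathcal N_\hbar)[\hbar^{-1}]\cong P[-n]\otimes\mathbb C((\hbar)).$$

Let $t^k$ be the number of cyclic torsion summands of $H^k(C)$. By (Q) and the universal coefficient theorem,
$$\dim\operatorname{Ext}^k_X(\mathcal L,\mathcal N\otimes E)=\dim\mathbb H^{k-n}(Z,P\otimes E)+t^k+t^{k+1}. \tag{1}$$

### 2.2. Hodge modules

We use *mixed Hodge module* in the following weak sense: a filtered regular holonomic $\mathcal D$-module with a real structure and a finite weight filtration, whose graded pieces are polarizable Hodge modules of the corresponding weights. De Rham complexes begin in degree $0$, and
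$$F_p\operatorname{DR}\mathcal G=[F_p\mathcal G\to\Omega^1\otimes F_{p+1}\mathcal G\to\cdots].$$
Let $\mathcal G$ be a mixed Hodge module on an $n$-dimensional manifold.

**(H1)** Morphisms of mixed Hodge modules are strict for $F$ [S1, 5.1.14]. In particular, a morphism is determined by its $\operatorname{gr}^F$.

**(H2)** Suppose the support of $\mathcal G$ is compact, and is projective or has a Kähler neighbourhood. Then
$$\mathbb H^k(\operatorname{gr}^F_p\operatorname{DR}\mathcal G)\cong\operatorname{gr}^F_p\mathbb H^k(\operatorname{DR}\mathcal G).$$
For pure modules, this statement and the purity of the cohomology are the direct image theorem. See [S1, 5.3.1; S2, 2.14] for the projective case and [S3; Mo1, §1.2] for the Kähler case. For mixed modules, the pure case says that $R\Gamma(\operatorname{DR}\mathcal G)$ is a mixed Hodge complex, and [De, 8.1.9] applies.

**(H3)** If $\mathcal G$ is pure with projective support and $A$ is ample on that support, then $\mathbb H^k(\operatorname{gr}^F_p\operatorname{DR}\mathcal G\otimes A)=0$ for $k>n$. With $A^{-1}$ in place of $A$, the groups vanish for $k<n$ [S2, 2.33].

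### 2.3. The microlocal $V$-filtration

For $f$ as in §2.1, set
$$B_f=\mathcal O_U[\hbar,\hbar^{-1}]\,e^{f/\hbar},\qquad F_pB_f=\hbar^{-p}\mathcal O_U[\hbar]\,e^{f/\hbar}.$$
This is a $\mathcal D_U$-module by formal differentiation. Under $\hbar=-\partial_t^{-1}$ and $e^{f/\hbar}=\delta(t-f)$, the submodule $B_f^+=\mathcal O_U[\hbar^{-1}]e^{f/\hbar}$ is the usual graph-embedding module. It carries the Kashiwara–Malgrange filtration $V$, indexed so that $\partial_tt-\alpha$ is nilpotent on $\operatorname{gr}_V^\alpha$.

The following facts are due to Saito [S1, §§3.2, 5.1–5.4; S4, §2]; see also [MSS, §§1.1, 1.5]. They are immediate when $f=0$.

**(V1)** $B_f$ has a decreasing filtration by $\mathcal D_U$-submodules $V^\beta$, locally indexed by $\frac1m\mathbb Z$ for some $m$, such that
$$\hbar V^\beta=V^{\beta+1},\qquad V^\alpha B_f=V^\alpha B_f^+\oplus F_{-1}B_f\quad(\alpha\le1).$$

**(V2)** Each $F_pV^\alpha B_f^+$ is $\mathcal O_U$-coherent, and $F$ is a good filtration of the $\mathcal D_U$-module $\operatorname{gr}_V^\alpha B_f^+$. For $\alpha>0$ we have $tF_pV^\alpha B_f^+=F_pV^{\alpha+1}B_f^+$.

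**(V3)** Up to a fixed shift of $F$, the module
$$\mathcal G_f=\bigoplus_{0<\alpha\le1}\mathcal G_f^\alpha,\qquad \mathcal G_f^\alpha=\operatorname{gr}_V^\alpha B_f,$$
underlies the mixed Hodge module with perverse sheaf $P_f$. The summands are the generalized eigenspaces of the monodromy. The weight filtration and the polarizations of its graded pieces are determined by the monodromy and the natural duality pairing on $P_f$.

These constructions commute with biholomorphisms and with pullback along a projection $U\times\Delta\to U$.

## 3. Two lemmas

Let $J_f^\beta\subset\mathcal O_U=\operatorname{gr}^F_0B_f$ be the filtration induced by $V$. Its terms are Saito's microlocal multiplier ideals, indexed left-continuously. Multiplication by powers of $\hbar$ gives
$$\operatorname{gr}_J^{\alpha+p}\mathcal O_U\cong\operatorname{gr}^F_p\mathcal G_f^\alpha\qquad(0<\alpha\le1,\ p\in\mathbb Z). \tag{2}$$
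The operator $\hbar\partial_i$ preserves $F$, raises $V$ by one, and acts on $\operatorname{gr}^F_0B_f$ as multiplication by $\partial_if$. Hence the Jacobian ideal satisfies
$$\operatorname{Jac}(f)\,J_f^\beta\subset J_f^{\beta+1}.$$
Under (2), the degree-one operator $\partial_if$ corresponds to the symbol of $\partial_i$.

**Lemma 1.** *The ideals $J_f^\beta$ are coherent. They equal $\mathcal O_U$ for $\beta\le0$, and for all $\beta$ away from the critical set. At a critical point,*
$$J_f^{\beta+1}=\operatorname{Jac}(f)\,J_f^\beta\qquad(\beta\gg0).$$
*The support of $\mathcal G_f$ is the whole critical set.*

*Proof.* By (V1), $F_{-1}\subset V^1$, so $F_0\subset V^0$ and $J_f^0=\mathcal O_U$. Away from the critical set $\mathcal G_f=0$, so by (2) the filtration has no jumps there.

Fix $0<\alpha\le1$. For $p\ge0$, (V1) identifies $J_f^{\alpha+p}$ with the coherent sheaf $Q_p=\operatorname{gr}^F_pV^\alpha B_f^+$. The operator $t$ acts on $Q=\bigoplus_p Q_p$ as multiplication by $f$. By (V2),
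$$Q/fQ=\operatorname{gr}^F\big(V^\alpha B_f^+/V^{\alpha+1}B_f^+\big)$$
is locally finitely generated over $\operatorname{Sym}T_U$. Thus $Q_{p+1}=T_UQ_p+fQ_{p+1}$ for large $p$. Since $f$ vanishes at each critical point, Nakayama's lemma gives $Q_{p+1}=T_UQ_p$ there. This is the displayed equality.

That equality forces the filtration to jump at every critical point. The last assertion follows from (2). ∎

**Lemma 2.** *Let $\Delta$ be a disc with coordinate $s$, and let $\operatorname{pr}:U\times\Delta\to U$ be the projection. Let $\mathcal F$ be an increasing union of coherent $\mathcal O_U$-modules.*

*(a) A coherent $\partial_s$-stable submodule $\mathcal K\subset\operatorname{pr}^*\mathcal F$ is the pullback of its image in any slice $s=s_1$.*

*(b) If $\mathcal F$ is coherent, an $\mathcal O$-linear endomorphism of $\operatorname{pr}^*\mathcal F$ that commutes with $\partial_s$ and is the identity on one slice is the identity.*

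*Proof.* (a) Work near $(x,s_1)$, where we may assume that $\mathcal F$ is coherent. Let $\mathcal K_{s_1}\subset\mathcal F$ be the image of $\mathcal K$ in the slice.

For a germ $a\in\mathcal K$, the image of $a$ in $\operatorname{pr}^*(\mathcal F/\mathcal K_{s_1})$ vanishes on the slice together with all its $s$-derivatives. It is therefore divisible by every power of $s-s_1$, and is zero by Krull's theorem. So $\mathcal K\subset\operatorname{pr}^*\mathcal K_{s_1}$, and Nakayama's lemma gives equality near $(x,s_1)$. The stalk $(\mathcal K_s)_x$ is thus locally constant in $s$, hence constant.

(b) Apply (a) to the image of the endomorphism minus the identity. ∎

## 4. Independence of the polarization

Let $I\subset\mathcal O_X$ be the ideal of $L$. The symplectic form identifies $\operatorname{gr}_I\mathcal O_X$ with $\mathcal S=\operatorname{Sym}T_L$.

A *chart* at $z\in Z$ is a symplectic open embedding $\kappa$ of a neighbourhood of $z$ into $T^*L$ such that:

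* $\kappa$ restricts to the zero section on $L$;
* $\kappa$ carries $M$ to the graph of $df$, where $f$ vanishes on $Z_{\rm red}$.

Charts exist. Take Darboux coordinates $(x,\xi)$ with $L=\{\xi=0\}$, and apply a shear $(x,\xi)\mapsto(x+\Lambda\xi,\xi)$ with $\Lambda$ a generic symmetric matrix.

A chart gives a local biholomorphism $\pi:M\to L$ that is the identity on $Z$. A *framing* is an isomorphism $\pi^*\mathcal L\cong\mathcal N$ whose square is pullback of top-degree forms. Locally a framing exists and is unique up to sign.

A framed chart transports $J_f^\beta\mathcal L$ to a filtration $\mathcal N_\kappa^\beta$ of $\mathcal N$. The generator $\xi_i$ of $I$ acts as $\partial_if$, so $I\mathcal N_\kappa^\beta\subset\mathcal N_\kappa^{\beta+1}$. By (2) we obtain an isomorphism of graded $\mathcal S$-modules
$$\gamma_\kappa:\operatorname{gr}_\kappa\mathcal N\xrightarrow{\ \sim\ }\mathcal L\otimes\operatorname{gr}^F\mathcal G_f.$$

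**Proposition 3.** *Let $\kappa_0,\kappa_1$ be framed charts at $z$, with functions $f_0,f_1$. Near $z$:*

*(a) The filtrations $\mathcal N_{\kappa_0}^\bullet$ and $\mathcal N_{\kappa_1}^\bullet$ coincide.*

*(b) We have $\gamma_{\kappa_1}\gamma_{\kappa_0}^{-1}=1\otimes\operatorname{gr}^F\tau$ for an isomorphism of mixed Hodge modules $\tau:\mathcal G_{f_0}\to\mathcal G_{f_1}$.*

*(c) On perverse sheaves, $\tau$ is up to sign induced by a local biholomorphism $\theta$ of $L$ with $f_1\circ\theta=f_0$ and $\theta|_Z=\mathrm{id}$.*

*Proof.* The conclusion defines an equivalence relation on germs of framed charts. It is unaffected by changing the sign of a framing.

**Step 1. A connected family of charts.** Choose coordinates $x$ on $L$. Since $\kappa_1\kappa_0^{-1}$ is symplectic and fixes the zero section, it has the form $(a(x,\xi),b(x,\xi))$ with
$$a=x+\Lambda(x)\xi+O(\xi^2),\qquad b=\xi+O(\xi^2).$$
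Put
$$\chi_s(x,\xi)=\big(a(x,s\xi),\,s^{-1}b(x,s\xi)\big),\qquad \kappa_s=\chi_s\kappa_0.$$
The $\chi_s$ form a holomorphic family, for $s\in\mathbb C$, of symplectic germs fixing the zero section, and $\chi_0=\mathrm{id}$.

The germ $\kappa_s$ is a chart exactly when
$$\det\big(1+s\Lambda(z)\operatorname{Hess}f_0(z)\big)\ne0.$$
This holds on the complement of a finite set, which is connected and contains $0$ and $1$. It therefore suffices to compare $\kappa_{s_0}$ with $\kappa_s$, for $s$ in a small disc $\Delta$ around any point $s_0$ of this complement.

Choose the framings continuously in $s$. Write $g(x,s)=f_s(x)$ and $f=f_{s_0}$. We work on a product neighbourhood $U_\Delta=U\times\Delta$ of $(z,s_0)$, which we shrink finitely many times.

**Step 2. The Hamilton–Jacobi equation.** The velocity field of $\chi_s$ is symplectic and vanishes on the zero section. It is therefore
$$\sum_i\big(H_{\xi_i}\partial_{x_i}-H_{x_i}\partial_{\xi_i}\big),\qquad H=\sum_{i,j}h_{ij}(x,\xi,s)\,\xi_i\xi_j.$$
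Write $g_i=\partial g/\partial x_i$. Differentiating $\xi_i=g_i$ along trajectories shows that $\partial_sg+H(x,d_xg,s)$ is independent of $x$. It vanishes at $x=z$, so
$$\partial_sg+H(x,d_xg,s)=0. \tag{3}$$
The family $\kappa_s$ is the identity on $L$. Hence the $g_i$ generate the ideal of $Z\times\Delta$ in $U_\Delta$.

**Step 3. Transport of vanishing cycles.** We use Moser's argument. Let $\theta_s$ be the flow, starting at time $s_0$, of
$$w=\sum_{i,j}h_{ij}(x,d_xg,s)\,g_j\,\partial_{x_i}.$$
By (3), $(\partial_s+w)g=0$, so $f_s\circ\theta_s=f$. The coefficients of $w$ lie in the ideal of $Z\times\Delta$. Therefore $\Theta(x,s)=(\theta_s(x),s)$ is the identity on that analytic subspace.

We have $g=f\circ\operatorname{pr}\circ\,\Theta^{-1}$. Thus, after a change of coordinates preserving $s$, the bifiltered module $B_g$ is pulled back from $B_f$. It follows that restriction to a slice takes $J_g^\beta$ to $J_{f_s}^\beta$ and $(\mathcal G_g,F)$ to $(\mathcal G_{f_s},F)$, compatibly with (2).

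The maps $\operatorname{pr}\circ\,\Theta^{-1}$ and $\operatorname{pr}$ agree on $Z\times\Delta$, which is the support of $P_g$. Hence $P_g\cong\operatorname{pr}^{-1}P_f[1]$. The Riemann–Hilbert correspondence gives an isomorphism of $\mathcal D_{U_\Delta}$-modules
$$\tau:\operatorname{pr}^*\mathcal G_f\xrightarrow{\ \sim\ }\mathcal G_g.$$
Its restriction $\tau_s$ to a slice corresponds to the isomorphism $P_f\cong P_{f_s}$ induced by $\theta_s$, and $\tau_{s_0}=\mathrm{id}$. So $\tau_s$ preserves the real structure, the monodromy and the duality pairing. By (V3), it also preserves the summands indexed by $\alpha$, the weights and the polarizations.

**Step 4. The connection defined by the evolving vacuum.** Replace each $h_{ij}$ by its first-order Taylor polynomial in $\xi$ at $\xi=d_xg$. This replaces $H$ by a polynomial $\widetilde H$ in $\xi$ whose terms have degrees $2$ and $3$. The functions $H$ and $\widetilde H$ agree to first order along $\xi=d_xg$.

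For $c=\sum c_\mu(x,s)\xi^\mu$, put $\operatorname{Op}(c)=\sum c_\mu(\hbar\partial_x)^\mu$. Define operators on $B_g$ by
$$\widehat H=\operatorname{Op}(\widetilde H)+\frac\hbar2\operatorname{Op}\Big(\sum_i\widetilde H_{x_i\xi_i}\Big),\qquad D=\partial_s+\hbar^{-1}\widehat H.$$
The operator $D$ commutes with $\hbar$. We compute its effect on each of the two filtrations.

First, $\widehat H\in\hbar^2\mathcal D_{U_\Delta}[\hbar]$. By (V1), $D-\partial_s$ maps $V^\beta$ into $V^{\beta+1}$. Thus
$$D\text{ preserves }V\text{ and induces }\partial_s\text{ on }\mathcal G_g. \tag{4}$$

Second, put $v=\sum_iH_{\xi_i}(x,d_xg,s)\,\partial_{x_i}$. For a holomorphic function $y$, the Leibniz rule gives
$$e^{-g/\hbar}\widehat H\big(ye^{g/\hbar}\big)=Hy+\hbar\Big(v(y)+\tfrac12\sum_{i,j}\widetilde H_{\xi_i\xi_j}g_{ij}\,y+\tfrac12\sum_i\widetilde H_{x_i\xi_i}\,y\Big)+O(\hbar^2),$$
with all symbols evaluated at $\xi=d_xg$. By the chain rule, the last two terms in the bracket add up to $\frac12(\operatorname{div}v)y$.

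The coefficient of $\hbar^{-1}$ in $e^{-g/\hbar}D(ye^{g/\hbar})$ is $(\partial_sg+H)y$, which vanishes by (3). Therefore
$$D\text{ preserves }F\text{ and induces }\nabla=\partial_s+v+\tfrac12\operatorname{div}v\text{ on }\operatorname{gr}^F_0B_g=\mathcal O_{U_\Delta}. \tag{5}$$

Together, (4) and (5) give three facts:

* (i) $\partial_s$ preserves each $F_p\mathcal G_g$.
* (ii) $\nabla$ preserves each $J_g^\beta$.
* (iii) The operators induced by $\nabla$ and $\partial_s$ correspond under (2).

**Step 5. Transport of half-densities.** By (i) and Lemma 2(a), $\tau^{-1}(F_p\mathcal G_g)=\operatorname{pr}^*F_p\mathcal G_f$. So each $\tau_s$ is an isomorphism of mixed Hodge modules.

Let $\pi_s:M\to L$ be the projection of the chart $\kappa_s$. By Hamilton's equations, $\psi_s=\pi_s\pi_{s_0}^{-1}$ is the flow of $v$. Trivialize $\mathcal L$ by $\sqrt{dx}$. The change from the framing at $s_0$ to the framing at $s$ is then the operator $\rho$ defined by
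$$(\rho y)(\psi_s(x),s)\,\det(d\psi_s(x))^{1/2}=y(x,s).$$
Differentiating in $s$ gives $\nabla\rho=\rho\,\partial_s$. By (ii), the coherent ideal $\rho^{-1}J_g^\beta$ is $\partial_s$-stable. By Lemma 2(a), it equals $\operatorname{pr}^*J_f^\beta$. Restricting to slices proves (a).

The coefficients of $v$ lie in the ideal of $Z\times\Delta$, so its flow is the identity on that subspace. The same ideal annihilates every $\mathcal O$-module $\operatorname{gr}_J^\beta\mathcal O_{U_\Delta}$. Hence $\operatorname{gr}\rho$ is $\mathcal O_{U_\Delta}$-linear.

Using (2), we now have two $\mathcal O_{U_\Delta}$-linear isomorphisms
$$\operatorname{gr}\rho,\ \operatorname{gr}^F\tau:\ \operatorname{pr}^*\operatorname{gr}^F_p\mathcal G_f^\alpha\longrightarrow\operatorname{gr}^F_p\mathcal G_g^\alpha.$$
Both commute with $\partial_s$: the first by (iii), the second because $\tau$ is $\mathcal D$-linear. Both are the identity at $s_0$. By Lemma 2(b) they are equal. This proves (b), and Step 3 gives (c). ∎

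**Corollary 4.** *There are a coherent decreasing filtration $\mathcal N^\beta$ of $\mathcal N$, indexed by $\frac1m\mathbb Z$ for some $m$, and a mixed Hodge module $\mathcal G$ on $L$ with support $Z$, with the following properties.*

*(a) $\mathcal N^\beta=\mathcal N$ for $\beta\le0$. Also $I\mathcal N^\beta\subset\mathcal N^{\beta+1}$, with equality at each stalk for $\beta\gg0$.*

*(b) As a filtered $\mathcal D$-module, $\mathcal G=\bigoplus_{0<\alpha\le1}\mathcal G^\alpha$. There are isomorphisms $\operatorname{gr}^{\alpha+p}\mathcal N\cong\mathcal L\otimes\operatorname{gr}^F_p\mathcal G^\alpha$ compatible with the action of $\mathcal S$.*

*(c) $\operatorname{DR}\mathcal G\cong P\otimes\varepsilon[-n]$, where $\varepsilon$ is a rank-one local system on $Z$ with monodromy in $\{\pm1\}$.*

*Proof.* The local filtrations glue by Proposition 3(a), and we put $\mathcal N^\beta=\mathcal N$ away from $Z$. Compactness gives a common denominator $m$. Lemma 1 gives (a).

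By (H1), the isomorphisms $\tau$ of Proposition 3(b) are unique, so they patch on overlaps. They satisfy the cocycle condition because the maps $\gamma_{\kappa_1}\gamma_{\kappa_0}^{-1}$ do. Hence the modules $\mathcal G_f$ glue, together with their real structures and filtrations.

Being a pure Hodge module is a local condition. The polarizations glue by Proposition 3(c), since multiplication by $-1$ preserves a bilinear pairing. This constructs $\mathcal G$, and the maps $\gamma_\kappa$ give (b).

By (P) and Proposition 3(c), the transition maps of $\operatorname{DR}\mathcal G[n]$ and of $P$ differ by signs. These signs are well defined because $P_f$ is nonzero near every point of $Z$, by Lemma 1. They form a locally constant cocycle, which defines $\varepsilon$. ∎

We will not need to determine $\varepsilon$.

## 5. The upper bound

Let $\mathcal B$ be a vector bundle on $M$. For $\beta=\alpha+p$ with $0<\alpha\le1$ and $p\in\mathbb Z$, put
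$$\mathcal Q^\beta=\operatorname{gr}^F_p\operatorname{DR}\mathcal G^\alpha\otimes_{\mathcal O_Z}\mathcal B|_Z.$$
By Corollary 4, this is a complex of coherent $\mathcal O_Z$-modules. It is acyclic for all but finitely many $\beta$, because $F$ is a good filtration and $Z$ is compact.

**Proposition 5.** *There is a finite spectral sequence whose first page consists of the groups $\mathbb H^k(\mathcal Q^\beta)$ and which converges to $\operatorname{Ext}^k_X(\mathcal L,\mathcal N\otimes\mathcal B)$. In particular,*
$$\dim\operatorname{Ext}^k_X(\mathcal L,\mathcal N\otimes\mathcal B)\le\sum_\beta\dim\mathbb H^k(\mathcal Q^\beta). \tag{6}$$

*Proof.* We deform to the normal cone of $L$. Let $u$ have degree $-1$, put $I^a=\mathcal O_X$ for $a\le0$, and set
$$\mathcal R=\bigoplus_{j\in\mathbb Z}I^{\lceil j/m\rceil}u^{-j},\qquad \widetilde{\mathcal N}=\bigoplus_{j\in\mathbb Z}(\mathcal N^{j/m}\otimes\mathcal B)\,u^{-j}.$$
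Then $\mathcal R/u\mathcal R=\mathcal S$, with $T_L$ in degree $m$, and $\widetilde{\mathcal N}/u\widetilde{\mathcal N}=\operatorname{gr}\mathcal N\otimes\mathcal B$.

Locally $\mathcal R$ is generated over $\mathcal O_X$ by $u$ and the elements $\eta_i=\xi_iu^{-m}$. The Koszul complex on the $\eta_i$ resolves $\mathcal R/(\eta)=\mathcal O_L[u]$. Indeed, each of its graded parts is the standard Koszul complex of powers of the ideal of the regular sequence $\xi$.

Working with sheaves of graded modules, define
$$\mathcal C_j=R\mathcal Hom_{\mathcal R}\big(\mathcal L[u],\widetilde{\mathcal N}\big)_j.$$
This complex is supported on $Z$. Locally it is the Koszul complex of $\xi_1,\dots,\xi_n$ with terms
$$\textstyle\bigwedge^q\mathbb C^n\otimes\mathcal N^{j/m+q}\otimes\mathcal B,\qquad 0\le q\le n. \tag{7}$$

*Small $j$.* Inverting $u$ gives a map $\mathcal C_j\to R\mathcal Hom_X(\mathcal L,\mathcal N\otimes\mathcal B)$. By (7) and Corollary 4(a), it is an isomorphism for $j\le-mn$.

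*Successive cones.* Multiplication by $u$ gives maps $\mathcal C_{j+1}\to\mathcal C_j$. Since $\mathcal L[u]\otimes^{\mathbf L}_{\mathcal R}\mathcal S=\mathcal L$, the cone of this map is
$$R\mathcal Hom_{\mathcal S}(\mathcal L,\operatorname{gr}\mathcal N\otimes\mathcal B)_j.$$
Compute it with the global Koszul resolution $\mathcal S\otimes\bigwedge^\bullet T_L\otimes\mathcal L$ of $\mathcal L$. By Corollary 4(b), the result is $\mathcal Q^{j/m}$.

*Large $j$.* Choose $j_0$ such that all these cones are acyclic for $j\ge j_0$. Then $\mathcal C_j\cong\mathcal C_{j_0}$ for $j\ge j_0$.

Fix $z\in Z$. By Corollary 4(a), $\widetilde{\mathcal N}_z$ is finitely generated over the Noetherian ring $\mathcal R_z$. Its Koszul cohomology is finitely generated and is annihilated by the $\eta_i$. It is therefore a finitely generated graded $\mathcal O_{L,z}[u]$-module, and so vanishes in large degrees $j$. Hence $\mathcal C_{j_0}$ is acyclic at every $z$.

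The finite tower $0\simeq\mathcal C_{j_0}\to\cdots\to\mathcal C_{-mn}$ gives the spectral sequence. ∎

## 6. Proofs of Theorems A and B

**Proof of Theorem A.** Write
$$e^k(E)=\dim\operatorname{Ext}^k_X(\mathcal L,\mathcal N\otimes E),\qquad b^k(E)=\dim\mathbb H^{k-n}(Z,P\otimes E).$$
The real local system underlying $E$ has a flat positive definite form, and its complexification is $E\oplus\overline E$. Hence $\mathcal G\otimes(E\oplus\overline E)$ is a mixed Hodge module. The conclusion of (H2) holds for it, and therefore for each filtered direct summand $\mathcal G^\alpha\otimes E$.

Take $\mathcal B=\mathcal O_M\otimes E$ in Proposition 5. By (H2) and Corollary 4(c),
$$\sum_\beta\dim\mathbb H^k(\mathcal Q^\beta)=\dim\mathbb H^k\big(\operatorname{DR}(\mathcal G\otimes E)\big)=b^k(E\otimes\varepsilon). \tag{8}$$
Combining equations (1), (6) and (8) gives
$$b^k(E)\le e^k(E)\le b^k(E\otimes\varepsilon). \tag{9}$$

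The local system $\varepsilon$ extends to a neighbourhood of $Z$, is unitary, and has trivial square. Applying (9) to $E\otimes\varepsilon$ gives $b^k(E\otimes\varepsilon)\le b^k(E)$. So both inequalities in (9) are equalities, which proves part 1.

Equation (1) now gives $t^k=0$ for all $k$. Thus every $H^k(C)$ is free, and the universal coefficient sequence identifies its reduction modulo $\hbar$ with the classical Ext group. This proves part 2. ∎

Equality in (6) also forces the spectral sequence of Proposition 5 to degenerate. Under the hypotheses of Theorem A, the Ext groups therefore carry a finite rationally indexed filtration with
$$\operatorname{gr}^{\alpha+p}\operatorname{Ext}^k_X(\mathcal L,\mathcal N\otimes E)\cong\operatorname{gr}^F_p\,\mathbb H^k\big(\operatorname{DR}(\mathcal G^\alpha\otimes E)\big). \tag{10}$$
The integer $p$ records the Hodge degree, and $\alpha$ records the monodromy eigenvalue.

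**Proof of Theorem B.** The weight filtration expresses $\operatorname{gr}^F_p\operatorname{DR}\mathcal G$ as a finite iterated extension of the corresponding complexes for polarizable pure Hodge modules supported on $Z_{\rm red}$.

Take $\mathcal B=A$. By (H3), $\mathbb H^k(\mathcal Q^\beta)=0$ for all $\beta$ and all $k>n$. For $\mathcal B=A^{-1}$, the same groups vanish for $k<n$. Now apply (6). ∎

## 7. Proof of Theorem C

Let
$$L=\{x^4+y^4+z^4=tw^4\}\subset\mathbb P^3\times\mathbb C.$$
This is a smooth threefold, and $K_L$ is trivial by adjunction. The function $t$ is proper, and its nonzero fibres $Y_t$ are K3 surfaces. Its only critical point is the vertex of the quartic cone $Y=Y_0$.

Take $X=T^*L$, let $M$ be the graph of $df$ for $f=t^2/2$, and choose the trivial square roots. Then $Z_{\rm red}=Y$ and
$$R\mathcal Hom_X(\mathcal O_L,\mathcal O_M)\cong(\Omega_L^\bullet,\ t\,dt\wedge).$$

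**The Ext group.** By the Barannikov–Kontsevich theorem, or by Theorem A,
$$\dim\operatorname{Ext}^4_X(\mathcal O_L,\mathcal O_M)=\dim\mathbb H^1(Y,P_f)=\dim H^4(L,\,Y_1\sqcup Y_{-1}).$$
We have $H^3(Y_{\pm1})=0$. The group $H^4(L)=H^4(Y)=\mathbb C$ is generated by the square of the hyperplane class, so it injects into $H^4(Y_1)$. The long exact sequence of the pair gives $\operatorname{Ext}^4_X(\mathcal O_L,\mathcal O_M)=0$.

**The virtual de Rham group.** Since $dt$ has an isolated zero, $(\Omega_L^\bullet,dt\wedge)$ is exact in degrees below $3$. It follows that
$$\mathcal E^0=0,\qquad \mathcal E^1\cong\mathcal O_Y,\qquad \mathcal E^2\cong\Omega^1_Y,\qquad \mathcal E^3\cong\mathcal O_L/t\operatorname{Jac}(t).$$
The last sheaf surjects onto $\mathcal O_Y$ with kernel of finite length. Since $\omega_Y\cong\mathcal O_Y$, Serre duality gives
$$h^2(\mathcal E^1)=h^2(\mathcal E^3)=1,\qquad h^2(\mathcal E^2)=\dim\operatorname{Hom}(\Omega_Y^1,\mathcal O_Y)\ge4.$$
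The inequality holds because $x\partial_w,\ y\partial_w,\ z\partial_w,\ w\partial_w$ are linearly independent vector fields on the cone $Y$.

Consider the spectral sequence
$$E_1^{p,q}=H^q(Y,\mathcal E^p)\Rightarrow\mathbb H^{p+q}(\mathcal E^\bullet,d).$$
The dimensions above give $\dim E_2^{2,2}\ge4-1-1=2$. All later differentials into or out of this position vanish, because $E_1^{p,q}=0$ unless $1\le p\le3$. Hence $\dim\mathbb H^4(\mathcal E^\bullet,d)\ge2$. ∎

This count applies to every $\mathbb C$-linear differential on $\mathcal E^\bullet$, so no other choice of $d$ can repair (BF). Since the square roots are trivial, the example also applies to the formulation with structure sheaves.
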